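\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathpazo}
\usepackage{enumerate}
\usepackage{xspace}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\neighb}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Lab}{\mathsf{Lab}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\dfc}{\mathsf{def}}
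\newcommand{\dist}{\mathrm{dist}}
\newcommand{\setcover}{\textnormal{\textsf{SetCover}}\xspace}
\newcommand{\clique}{\textnormal{\textsf{Clique}}\xspace}
\newcommand{\csp}{\textnormal{\textsf{2-CSP}}\xspace}
\newcommand{\FPT}{\textnormal{\textsf{FPT}}\xspace}
\newcommand{\Wone}{\textnormal{\textsf{W[1]}}\xspace}
\newcommand{\PIH}{\textnormal{\textsf{PIH}}\xspace}

\title{On Logarithmic Hardness of Approximation of\\ Parameterized Set Cover:\\ Threshold Graphs from Self-Separating Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a set system of size $N$ has a cover by $k$ sets, the greedy algorithm finds a cover by $k(1+\ln N)$ sets. We ask whether running time $F(k)\cdot N^{O(1)}$ allows anything better. The threshold graph reductions of Lin (ICALP'19) and of Karthik and Livni-Navon (SOSA'21) give hardness factors of about $(\log N)^{1/k}$, and three recent papers raise this to about $\log N/\log\log N$. We prove that approximation within $\log N/g(k)$ is \Wone-hard for every computable, nondecreasing, unbounded function $g$. This answers a question of Lin and Zheng, and rules out \FPT algorithms with ratio $o(\log N)$ unless $\Wone=\FPT$.

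We then turn to the leading constant. Under the Parameterized Inapproximability Hypothesis, no \FPT algorithm has ratio $(1-\epsilon)\ln N$, so the greedy algorithm is optimal. A hypothesis of this kind is necessary: for randomized algorithms, beating the greedy constant is equivalent to refuting the search form of the hypothesis, and also to achieving every positive constant.

Both reductions are deterministic. They use the threshold graph of a new kind of code, whose coordinates are indexed by its own messages, and in which every small set of messages is almost separated by a coordinate belonging to that set.
\end{abstract}

\section{Introduction}\label{sec:intro}

The approximability of \setcover in polynomial time is settled. The greedy algorithm has ratio $1+\ln|\cU|$ on a universe $\cU$ \cite{C79}, and improving the leading constant is \textsf{NP}-hard \cite{F98,DS14}. Its exact parameterized complexity is settled as well: deciding whether $k$ sets suffice is \textsf{W[2]}-complete \cite{DF95}. This paper concerns the combination of the two relaxations, in which an algorithm may run in time $F(k)\cdot N^{O(1)}$ on instances of size $N$ and may also return an approximate solution. The known lower bounds came in two stages.

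\medskip\noindent\textbf{Threshold Graphs and Distributed PCPs.} Chen and Lin \cite{CL19} ruled out constant ratios under $\Wone\neq\FPT$, building on the threshold graphs of \cite{L18}. Karthik, Laekhanukit and Manurangsi \cite{KLM19} reached $(\log N)^{1/\mathrm{poly}(k)}$ through distributed PCPs. Lin \cite{L19} gave a threshold graph composition with gap about $(\log N/\log\log N)^{1/k}$. Karthik and Livni-Navon \cite{KN21} showed that any error correcting code yields a threshold graph for this composition, with a gap given by the collision number of the code. They also observed that no choice of code takes the composition past Lin's bound.

\medskip\noindent\textbf{Enumeration of Hashed Non-Solutions.} In September 2026, Guruswami and Ren \cite{GR26} and Lin and Zheng \cite{LZ26} removed the exponent $1/k$. Both papers report that Karthik did so independently. Their reductions hash the labels to a small alphabet and create a universe element for each small collection of hashed labels that contains no solution. This proves \Wone-hardness of a factor $\Omega_k(\log N/\log\log N)$, the best bound that we are aware of. Lin and Zheng ask whether $\log N/f(k)$ is \Wone-hard for some computable $f$. Behind this lies a sharper question:

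\begin{center}
\textit{Is the greedy algorithm optimal among fixed parameter algorithms for \setcover?}
\end{center}

\subsection{Our Results}\label{sec:results}

Our first result answers the question of Lin and Zheng.

\begin{theorem}[Logarithmic Gap; see Theorem~\ref{thm:wone} and Corollary~\ref{cor:wone}]\label{thm:woneintro}
Let $g$ be computable, nondecreasing and unbounded. Given a set system of size $N$ and a parameter $k$ with $g(k)\le\log N$, it is \Wone-hard to distinguish between the following cases.
\begin{description}
\item[Completeness:] There is a cover of size $k$.
\item[Soundness:] There is no cover of size $k\cdot\log N/g(k)$.
\end{description}
\end{theorem}

Since $k\le N$, this excludes \FPT algorithms with ratio $\log N/g(N)$, that is, with ratio $o(\log N)$ in the effective sense. It leaves room for a ratio such as $0.01\ln N$. Our second result closes that room under the Parameterized Inapproximability Hypothesis (\PIH) \cite{LRSZ20}, which says that parameterized \csp is hard to approximate within some constant factor.

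\begin{theorem}[Optimal Gap; see Theorem~\ref{thm:pih} and Corollary~\ref{cor:pih}]\label{thm:pihintro}
Assuming \PIH, for every $\epsilon>0$, no \FPT algorithm distinguishes between the following cases.
\begin{description}
\item[Completeness:] There is a cover of size $k$.
\item[Soundness:] There is no cover of size $k\cdot(1-\epsilon)\ln N$.
\end{description}
\end{theorem}

One would like to have Theorem~\ref{thm:pihintro} under $\Wone\neq\FPT$ alone. We do not prove that. Our third result shows that the only obstacle is the hardness of approximating \csp itself.

\begin{theorem}[Equivalence]\label{thm:equiv}
For bounded-error randomized \FPT algorithms, the following are equivalent.
\begin{enumerate}[(a)]
\item For every $\gamma>0$, there is an algorithm that finds an assignment of value at least $1-\gamma$ in every satisfiable \csp instance.
\item For every $\epsilon>0$, there is a $(1+\epsilon\ln|\cU|)$-approximation algorithm for $k$-\setcover.
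\item For some $\epsilon>0$, there is a $(1+(1-\epsilon)\ln N)$-approximation algorithm for $k$-\setcover.
\end{enumerate}
\end{theorem}

Thus the best leading constant is either $1$ or arbitrarily small. The new direction is (c)$\Rightarrow$(a). The direction (a)$\Rightarrow$(b) follows the reduction from maximum coverage to \csp of Karthik, Lee and Manurangsi \cite{KLM24} and the element sampling of \cite{DIMV14}.

\PIH was derived from the Exponential Time Hypothesis in \cite{GLRSW24}. Refutations of the latter hypothesis have since been announced (see the discussion in \cite{CLZ26}), and we make no use of it. To our knowledge it is open whether $\Wone\neq\FPT$ implies \PIH.

\medskip\noindent\textbf{Comparison to \cite{KN21} and \cite{LZ26}.} Like the reductions in these papers, ours scale with the size of the universe. For universes of size $\rho\log|\cS|$, where $\cS$ is the family of sets, Lin and Zheng prove hardness of the ratio $\Omega_k(\log\rho/\log\log\rho)$ and note that $\ln\rho+O(1)$ is achievable in polynomial time. We obtain $\Omega_k(\log\rho)$ under $\Wone\neq\FPT$ and $(1-\epsilon)\ln\rho$ under \PIH, for $\rho$ ranging from a function of $k$ to a polynomial in $|\cS|$. On the other hand, our reductions increase the parameter considerably. They do not give running time lower bounds of the form $N^{\Omega(k)}$, which \cite{LZ26} obtain for their smaller gap. We have not tried to optimize constants.

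\subsection{Our Techniques}\label{sec:techniques}

Think of a universe element as a certificate that a list of $h$ chosen sets contains no solution. In \cite{GR26,LZ26} the certificate spells out the hashed list, at a cost of about $\log h$ bits per set. This is the source of the $\log\log N$. We need certificates that cost $O_k(1)$ bits per set.

\medskip\noindent\textbf{Self-Separating Codes.} In a code of large distance, every small set $X$ of messages is separated by some coordinate. We index the coordinates by the messages, and ask that $X$ be almost separated by a coordinate \emph{that lies in $X$}. We then form the threshold graph of \cite{KN21} from such a code. The effect is that each vertex $v$ of a clique carries hashes of the other vertices, computed with $v$ as the key. Within any list of $\log^2 n$ vertices, a constant number of the clique's own vertices then pin down the rest to a set of size $2k$.

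Our code is a polynomial, as in random algebraic constructions of extremal graphs \cite{B15}. We find its coefficients deterministically by computing annihilating polynomials, a technique used for example in \cite{HS80,KV22}.

\medskip\noindent\textbf{Composition with the Input Graph.} A certificate now has to record only which vertices do the pinning, and a clique-free graph on $2k$ points. Vertices are named by their index in a small set, much as in adjacency labelings of sparse graphs \cite{KNR92}. Each chosen set reads a constant number of symbols of the certificate. This gives Theorem~\ref{thm:woneintro}.

\medskip\noindent\textbf{Reaching the Optimal Constant.} The partition systems of Feige \cite{F98} give the right constant, provided that the chosen labels rarely agree. The usual soundness of label cover says nothing here, because the lists are much longer than the number of vertices. We build a label cover instance that is sound against such lists. It applies our threshold graph to a Hadamard encoding of the assignment, an encoding familiar from \cite{L21}, and the analysis is a sample compression argument in the style of \cite{LW86}. Agreement is still possible, but only on a $2^{-\Omega(k)}$ fraction of the edges. We handle those edges by adding rarely used parts to Feige's partitions, in which the certificate of Theorem~\ref{thm:woneintro} takes over. Its overhead is polynomial in $k$, so its total cost is negligible.

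\subsection{Organization of the Paper}
Section~\ref{sec:prelim} fixes definitions and tools. Section~\ref{sec:threshold} constructs the codes and the threshold graphs, and Section~\ref{sec:gap} uses them to prove Theorem~\ref{thm:woneintro}. Section~\ref{sec:label} builds the label cover instance. Section~\ref{sec:setcover} proves Theorems~\ref{thm:pihintro} and~\ref{thm:equiv}, and Section~\ref{sec:open} lists open problems. Two routine proofs appear in the appendix.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for $\log_2$, $\neighb(v)$ for the neighborhood of $v$, and $\dist$ for unnormalized Hamming distance. A number is \emph{large in terms of $k$} if it exceeds a suitable computable function of $k$, which may also depend on fixed rational constants $\gamma$ and $\epsilon$. Constants hidden in $O(\cdot)$ are absolute.

\subsection{Problems}

\paragraph{$k$-\setcover problem.} An instance is a universe $\cU$, an indexed family $\cS$ of subsets of $\cU$, and a parameter $k$. Its size is $N=|\cU|+|\cS|$. A \emph{cover of size $h$} is a subfamily of at most $h$ sets whose union is $\cU$. On instances that have a cover of size $k$, an $\alpha$-approximation algorithm must return a cover of size $\alpha k$.

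\paragraph{$k$-\clique problem.} An instance is a $k$-partite graph $\Gamma$ on $V=V_1\dot\cup\cdots\dot\cup V_k$, and the question is whether $\Gamma$ has a $k$-clique. This problem is \Wone-complete. Adding isolated vertices lets us assume that $|V|$ is large in terms of $k$. A \emph{transversal} is a set with exactly one vertex in each part.

\paragraph{\csp problem.} An instance $\Pi$ has $k$ variables over $[n]$ and a nonempty list of at most $k$ constraints, each on two distinct variables. The value of an assignment is the fraction of constraints that it satisfies, and $\val(\Pi)$ is the largest value. Adding unconstrained variables and duplicating symbols of the alphabet do not change $\val(\Pi)$. So the bound on the number of constraints loses no generality, and we may assume that $k$ is large and that $n$ is large in terms of $k$.

\subsection{Hypotheses}

An algorithm is \FPT if its running time is a computable function of the parameter times a polynomial in the input size.

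\begin{hypothesis}[$\Wone\neq\FPT$]
No \FPT algorithm solves $k$-\clique.
\end{hypothesis}

\begin{hypothesis}[\PIH \cite{LRSZ20}]
For some $\gamma>0$, no \FPT algorithm distinguishes \csp instances with $\val(\Pi)=1$ from those with $\val(\Pi)\le 1-\gamma$.
\end{hypothesis}

\subsection{Codes and Hitting Sets}

For a prime $p$ and $d\le s\le p$, the Reed--Solomon code $\F_p^d\to\F_p^s$ has distance $s-d+1$. We also use perfect hashing.

\begin{theorem}[\cite{AYZ95,NSS95}]\label{thm:hash}
Given an integer $h\geq 2$ and a set $I$ with $|I|\ge2$, one can construct in time $(h|I|)^{O(1)}$ a family of $h^{O(1)}\log|I|$ maps $I\to[h^2]$ such that every subset of $I$ of size at most $h$ is mapped injectively by one of them.
\end{theorem}

A \emph{box} in $\Omega^I$ is a product $\prod_{i\in I}\Omega_i$ of nonempty subsets of $\Omega$. It \emph{restricts} the coordinates $i$ with $\Omega_i\neq\Omega$, and its \emph{volume} is the fraction of $\Omega^I$ that it contains. The next lemma follows from the splitting method of Naor, Schulman and Srinivasan \cite{NSS95}. We prove it in Appendix~\ref{app:box}.

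\begin{lemma}[Hitting Boxes]\label{lem:box}
Let $h$ be large in terms of $|\Omega|$, let $|I|\ge2$, and let $\Lambda\ge1$ be an integer. In time polynomial in $|I|$, $\Lambda$ and $2^{h^{2/3}}$, one can construct a set of at most $\Lambda\cdot 2^{h^{2/3}}\log|I|$ strings in $\Omega^I$ that meets every box of volume at least $1/\Lambda$ restricting at most $h$ coordinates.
\end{lemma}

\section{Construction of Threshold Graphs}\label{sec:threshold}

\subsection{Self-Separating Codes}

\begin{definition}[Self-Separating Code]
Let $C:V\to\Sigma^V$. For $X\subseteq V$ and $v\in V$, the \emph{defect} of $X$ at $v$ is
\[\dfc_v(X)=|X|-|\{C(u)_v: u\in X\}|.\]
We call $C$ \emph{$(r,h)$-self-separating} if $\sum_{v\in X}\dfc_v(X)\le r|X|$ for all $X\subseteq V$ with $|X|\le h$.
\end{definition}

\begin{lemma}\label{lem:code}
Let $r\ge1$ be an integer, let $n=|V|$ be large in terms of $r$, and let $h=\lfloor(\log n)^{1/25}\rfloor$. An $(r,h)$-self-separating code $C:V\to\Sigma^V$ with $|\Sigma|\le 4n^{1/r}$ can be computed in time $n^{O(1)}$.
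\end{lemma}

\begin{proof}
Take a prime $q\in[n^{1/r},4n^{1/r}]$, let $\Sigma=\F_q$, and identify $V$ with a subset of $\F_q^r$. Put $P=h^2$ and $M=2rP^3$. Since $M^3\le 8r^3(\log n)^{18/25}$ and $n$ is large, we have $2^{M^3}\le q$.

\paragraph{A family of codes.} View $x\in\F_q^{2r}$ as the coefficient vector of a polynomial $x(s)$ of degree less than $2r$, and define
\[\psi(x)=\big(x(s)^e\big)_{0\le s<2rP^2,\ 0\le e<P}\in\F_q^M.\]
Any $P$ or fewer distinct points $x$ take distinct values at one of these $s$, because each pair agrees on fewer than $2r$ values of $s$. By the Vandermonde determinant, their vectors $\psi(x)$ are linearly independent. For $\xi\in\F_q^M$ define $C_\xi(u)_v=\langle \xi,\psi(v,u)\rangle$. Call $\xi$ \emph{bad} if $C_\xi$ is not $(r,h)$-self-separating.

\paragraph{Bad vectors lie in few small varieties.} Suppose that $X=\{x_1,\dots,x_m\}$, with $m\le h$, shows that $\xi$ is bad. For each $i$, fix a representative of each fiber of the map $j\mapsto C_\xi(x_j)_{x_i}$. Every $j$ that differs from the representative $j'$ of its fiber gives a vector
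\[\psi(x_i,x_j)-\psi(x_i,x_{j'})\]
orthogonal to $\xi$. There are at least $E=rm+1$ such vectors. They are linearly independent, since the $m^2\le P$ vectors $\psi(x_i,x_j)$ are. Take $E$ of them as the rows of a matrix $B(x)$, where $x=(x_1,\dots,x_m)\in\F_q^{rm}$, and take a set $J$ of $E$ columns with $\det B_J(x)\neq0$. Let $J^c$ denote the remaining columns. As $B(x)\xi=0$, the vector $\xi$ is the value at $\eta=\xi_{J^c}/\det B_J(x)$ of the map $\Phi$ given by
\[\Phi(x,\eta)_{J^c}=\det B_J(x)\cdot\eta,\qquad \Phi(x,\eta)_J=-\operatorname{adj}(B_J(x))\,B_{J^c}(x)\,\eta .\]
This is a polynomial map into $\F_q^M$ in $rm+M-E=M-1$ variables, of degree at most $EP\le M$. It depends only on $m$, on the chosen $E$ triples $(i,j,j')$, and on $J$. We list the maps for all choices of these data. There are at most $h\cdot2^{h^3}\cdot2^M\le4^M$ of them.

\paragraph{Avoiding the varieties.} Let $\Delta=M^{2M}$. A polynomial $R$ in $M$ variables with individual degrees less than $\Delta$ has $\Delta^M$ coefficients. The composition $R\circ\Phi$ has degree less than $M^2\Delta$, so it has at most $(M^2\Delta)^{M-1}<\Delta^M$ coefficients. Solving a linear system therefore gives a nonzero $R_\Phi$ with $R_\Phi\circ\Phi=0$. Every bad $\xi$ is a zero of $\prod_\Phi R_\Phi$. This product is nonzero and has individual degrees less than $4^M\Delta\le 2^{M^3}\le q$. So it does not vanish on all of $\{0,\dots,4^M\Delta-1\}^M$. We search this grid for a point $\xi$ at which it is nonzero, and output $C_\xi$. Finding $\xi$ takes $2^{O(M^3)}\le n^{O(1)}$ field operations.
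\end{proof}

\subsection{The Threshold Property}

The following graph is that of \cite{KN21}, with the coordinates of the code identified with its messages.

\begin{definition}[Threshold Graph]\label{def:threshold}
Let $V=V_1\dot\cup\cdots\dot\cup V_k$ and $C:V\to\Sigma^V$. The threshold graph is the bipartite graph between $A=V\times\Sigma^k$ and $V$ in which $a=(v,s)$ is adjacent to $u\in V_j$ if and only if $C(u)_v=s_j$. We call $\bar a=v$ the \emph{base} of $a$, and write $\bar\alpha=\{\bar a:a\in\alpha\}$ for $\alpha\subseteq A$.

A \emph{bundle} is a nonempty set $\alpha\subseteq A$ whose members have bases in pairwise distinct parts and which satisfies $\bar\alpha\subseteq\neighb(a)$ for all $a\in\alpha$. A set $X\subseteq V$ is \emph{$r$-thin} if $\sum_j\max(|X\cap V_j|-1,0)\le r$.
\end{definition}

Nonempty subsets of bundles are bundles, and subsets of $r$-thin sets are $r$-thin. Throughout the paper we fix
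\[t=101.\]

Suppose that every set $X\subseteq V$ has been given its own linear order $<_X$. For $a\in A$ define
\[X[a]=\{u\in X\cap\neighb(a): u\ge_X\bar a\}\]
if $\bar a\in X$, and $X[a]=\emptyset$ otherwise. For a sequence $\sigma=(a_1,\dots,a_j)$ put $X[\sigma]=X[a_1][a_2]\cdots[a_j]$, which is $X$ when $j=0$. The \emph{trace} of a bundle $\alpha$ with $\bar\alpha\subseteq X$ is the sequence $\tr_X(\alpha)=(a_1,\dots,a_t)$ in which $a_j$ is the member of $\alpha$ whose base comes first in the order of $X[a_1,\dots,a_{j-1}]$. Repetitions are allowed.

\begin{lemma}[Threshold Property]\label{lem:threshold}
Let $n=|V|$ be large in terms of $k$ and $r$, and let $C$ be the code of Lemma~\ref{lem:code}. Then $|A|\le4^kn^{1+k/r}$, and there are orders $<_X$, each computable in time $n^{O(1)}$, with the following properties.
\begin{description}
\item[Completeness:] Every transversal is $\bar\alpha$ for some bundle $\alpha$.
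\item[Compression:] If $\alpha$ is a bundle with $\bar\alpha\subseteq X$, then $\tr_X(\alpha)\in\alpha^t$ is well defined and $\bar\alpha\subseteq X[\tr_X(\alpha)]$.
\item[Soundness:] If $|X|\le\log^2n$, then $X[\sigma]$ is $r$-thin for every $\sigma\in A^t$.
\end{description}
\end{lemma}

\begin{proof}
The bound on $|A|$ is immediate.

\paragraph{Completeness.} Given a transversal $\{v_1,\dots,v_k\}$ with $v_j\in V_j$, take the $k$ vertices $(v_i,(C(v_j)_{v_i})_{j\in[k]})$ of $A$.

\paragraph{Compression.} This holds for any choice of orders. If $\bar\alpha\subseteq Y$ and $\bar a$ is first among $\bar\alpha$ in $<_Y$, where $a\in\alpha$, then $\bar\alpha\subseteq Y[a]$ because $\bar\alpha\subseteq\neighb(a)$. Apply this $t$ times.

\paragraph{Soundness.} Let $h$ be as in Lemma~\ref{lem:code}. We claim that every nonempty $Y\subseteq V$ contains a \emph{pivot}: a vertex $v$ such that for every $a$ with base $v$, the set $Y\cap\neighb(a)$ is $r$-thin or has size at most $|Y|/\sqrt h$. Note that each set $Y\cap\neighb(a)\cap V_j$ lies in one fiber of $u\mapsto C(u)_v$.

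If $|Y|\le h$, choose $v\in Y$ of least defect. Then $\dfc_v(Y)\le r$, and so $Y\cap\neighb(a)$ is $r$-thin.

If $|Y|>h$, choose $v\in Y$ to minimize the size of the largest fiber of $u\mapsto C(u)_v$ on $Y$, and let $b$ be this minimum. Let $Y'$ be a uniformly random $h$-subset of $Y$. For each $v'\in Y$, looking only at the largest fiber for $v'$ gives
\[\Exp[\dfc_{v'}(Y')\mid v'\in Y']\ge b(h-1)/|Y|-1.\]
Since $\sum_{v'\in Y'}\dfc_{v'}(Y')\le rh$ always, the right side is at most $r$. Hence $|Y\cap\neighb(a)|\le kb\le k(r+1)|Y|/(h-1)\le|Y|/\sqrt h$, as $n$ is large. This proves the claim.

Define $<_X$ by repeatedly removing a pivot of what remains of $X$, and listing the vertices in order of removal. Then every $X[a]$ is $r$-thin or has size at most $|X|/\sqrt h$. If $X[\sigma]$ is not $r$-thin for some $\sigma\in A^t$, then neither is any intermediate set, and $|X[\sigma]|\le(\log^2n)/h^{t/2}$. This is less than $1$ for large $n$, since $t/50>2$. But the empty set is $r$-thin.
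\end{proof}

\section{$k$-\setcover: Logarithmic Gap by Threshold Graph Composition}\label{sec:gap}

We first compose the threshold graph with a $k$-\clique instance to obtain a family of tests. Both of our reductions use it. Put $Q=(t+2)^3$ and $K_0=\binom k{t+2}$.

\begin{lemma}[Local Tests]\label{lem:test}
Let $\Gamma$ be a $k$-partite graph on $n$ vertices, where $k\ge t+2$ and $n$ is large in terms of $k$. In time $n^{O(1)}$ one can compute a set $I$, an alphabet $\Omega$ with $|\Omega|\le2^{2k^2}$, and a family $\cT$ of polynomial time tests. Each test names $t+2$ vertices of $\Gamma$, and accepts or rejects each $z\in\Omega^I$. Moreover:
\begin{description}
\item[Completeness:] If $\Gamma$ has a $k$-clique, there are $K_0$ tests such that every $z\in\Omega^I$ is rejected by at least one of them.
\item[Soundness:] Let $\cT'$ be a set of at most $(\log n)^{3/2}$ tests whose named vertices contain no $k$-clique. There are a string $z^*$ and, for each $\tau\in\cT'$, a set $I_\tau$ of at most $Q$ coordinates, such that $\tau$ accepts every $z$ that agrees with $z^*$ on $I_\tau$.
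\end{description}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:threshold} to the vertex set $V$ of $\Gamma$ with $r=k$, so that $|A|\le n^3$. A string $z$ has three kinds of coordinates.
\begin{itemize}
\item For each $\sigma\in A^j$ with $0\le j<t$ and each pair of distinct vertices of $V$, it gives an orientation of the pair.
\item For each $\sigma\in A^t$ and each $u\in V$, it gives a number $z(\sigma,u)\in[2k]$.
\item For each $\sigma\in A^t$, it gives a simple graph $z(\sigma)$ on $[2k]$ with no $k$-clique.
\end{itemize}
Let $\Omega$ be the product of these three ranges. At each coordinate only the relevant component is read. We have $|\Omega|\le 4k\cdot2^{k(2k-1)}\le2^{2k^2}$.

Every bundle $\tau$ defines the following procedure on $z$.
\begin{enumerate}
\item Start with the empty sequence $\sigma$, and repeat the following $t$ times. Read the tournament that $z$ gives on $\bar\tau$ for $\sigma$. If it has a directed triangle, reject. Otherwise it is transitive; append to $\sigma$ the member of $\tau$ whose base is its source.
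\item Accept if the numbers $z(\sigma,u)$ for $u\in\bar\tau$ are distinct and pairwise adjacent in $z(\sigma)$. Otherwise reject.
\end{enumerate}
Let $\cT$ consist of the bundles $\tau$ of size $t+2$ for which $\bar\tau$ is a clique of $\Gamma$. The test $\tau$ names $\bar\tau$.

\paragraph{Runtime and Size.} Both $|I|$ and $|\cT|$ are $n^{O(1)}$. On a given string, a test reads at most $t\binom{t+2}2+t+3\le Q$ coordinates.

\paragraph{Completeness.} Let $\alpha$ be a bundle whose base is a $k$-clique. We take its $K_0$ subsets of size $t+2$. Fix $z$. The procedure of $\alpha$ rejects $z$, since $z(\sigma)$ has no $k$-clique. It does so because of a directed triangle while $|\sigma|\le t-1$, or because of a pair of vertices while $|\sigma|=t$. Choose $\tau\subseteq\alpha$ of size $t+2$ containing the members of $\sigma$ and the members whose bases form that triangle or pair. A subtournament of a transitive tournament that contains its source is transitive and has the same source. So $\tau$ builds the same sequence $\sigma$, and rejects for the same reason.

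\paragraph{Soundness.} Let $X$ be the set of named vertices, so that $|X|\le\log^2n$. We define $z^*$ as follows. For $|\sigma|<t$, orient the pairs inside $X[\sigma]$ from earlier to later in the order of $X[\sigma]$. For $|\sigma|=t$, the set $X[\sigma]$ is $k$-thin and so has at most $2k$ vertices. Number them injectively, and let $z^*(\sigma)$ be the resulting copy of the subgraph of $\Gamma$ induced on $X[\sigma]$, padded with isolated vertices. This graph has no $k$-clique. All other entries are arbitrary.

On $z^*$, a test $\tau\in\cT'$ builds the sequence $\sigma=\tr_X(\tau)$. Since $\bar\tau\subseteq X[\sigma]$ and $\bar\tau$ is a clique, it accepts. Let $I_\tau$ be the set of coordinates that it reads.
\end{proof}

\begin{theorem}\label{thm:wone}
There are a constant $c$ and an algorithm with the following behavior. It receives a $k$-partite graph $\Gamma$ on $n$ vertices, with $k\ge t+2$, and an integer $\rho\le n$ that is large in terms of $k$. In time $n^{O(1)}$ it outputs a set system $(\cU,\cS)$ such that:
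\begin{description}
\item[Size:] $n\le|\cS|\le n^c$ and $|\cU|\le\rho\log n$.
\item[Completeness:] If $\Gamma$ has a $k$-clique, there is a cover of size $K_0$.
\item[Soundness:] If $\Gamma$ has no $k$-clique, there is no cover of size $\log\rho/(ck^2)$.
\end{description}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:test}. Let $\cU\subseteq\Omega^I$ be given by Lemma~\ref{lem:box} with $h=\lfloor\log\rho\rfloor$ and $\Lambda=\lceil\sqrt\rho\,\rceil$. Then $|\cU|\le\rho\log n$. For each $\tau\in\cT$, let $\cS$ contain the set of all $z\in\cU$ that $\tau$ rejects. Add empty sets if needed so that $|\cS|\ge n$. Completeness is that of Lemma~\ref{lem:test}.

For soundness, take at most $\log\rho/(4Qk^2)$ tests. The strings that agree with $z^*$ on all of their sets $I_\tau$ form a box. It restricts at most $\log\rho/(4k^2)\le h$ coordinates, and so has volume at least $\rho^{-1/2}$. It therefore contains an element of $\cU$, and all the chosen tests accept this element.
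\end{proof}

\begin{cor}\label{cor:wone}
Let $g$ be computable, nondecreasing and unbounded. It is \Wone-hard, with parameter $K$, to distinguish set systems that have a cover of size $K$ from those that have no cover of size $K\log N/g(K)$. This holds even when $g(K)\le\log N$.
\end{cor}

\begin{proof}
Let $c\ge2$ be as in Theorem~\ref{thm:wone}. Given $k\ge t+2$, compute $m$ with $g(mK_0)\ge c(c+2)k^2K_0$, and let $K=mK_0$. Pad $\Gamma$ so that $n$ is large in terms of $k$ and $n\ge\max(m,2^{g(K)})$. Apply the theorem with $\rho=n$, and take $m$ disjoint copies of the output. Then $n\le N\le n^{c+2}$. If $\Gamma$ has a $k$-clique, there is a cover of size $K$. Otherwise every cover has more than $m\log n/(ck^2)\ge K\log N/g(K)$ sets.
\end{proof}

\section{Label Cover with Soundness against Long Lists}\label{sec:label}

A \emph{label cover instance} consists of a bipartite graph on $\cL\dot\cup\cR$, pairwise disjoint sets $\Lab(\cdot)$ of labels for its vertices, and a projection $\alpha\mapsto\alpha|_f$ from $\Lab(e)$ to $\Lab(f)$ for each edge $(e,f)\in\cL\times\cR$. It is \emph{satisfiable} if one can choose a label for each vertex so that all projections are respected.

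The soundness condition below says that each right label $\beta$ has a small set $Z_\beta$ of permitted neighbors, and that every listed left label is permitted along almost all of its edges. There are two error terms. The first is a small constant. The second has to be much smaller than any inverse polynomial in $k$.

\begin{lemma}\label{lem:label}
Fix $\gamma,\epsilon\in(0,1)$ and an integer $w$ with $(1-\gamma)^w\le\epsilon/4$. Let $\Pi$ be a \csp instance with $k$ variables over $[n]$, where $k$ is even and large in terms of $w$ and $\epsilon$, and $n$ is large in terms of $k$. In time $n^{O(w)}$ one can compute a label cover instance with the following properties.
\begin{description}
\item[Size:] The graph is biregular, its size is bounded by a computable function of $k$, and its right degree $D$ is at most $e^{k^3}$. There are $n^{O(w)}$ labels.
\item[Completeness:] If $\val(\Pi)=1$, the instance is satisfiable.
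\item[Soundness:] Let $H$ be a set of at most $(\log n)^{3/2}$ left labels. Either one can compute from $H$, in time $n^{O(w)}$, an assignment to $\Pi$ of value more than $1-\gamma$, or there are sets $Z_\beta\subseteq\neighb(f)$, for $f\in\cR$ and $\beta\in\Lab(f)$, such that
\begin{enumerate}[(i)]
\item $|Z_\beta|\le\epsilon D/2$ for all $\beta$, and
\item $\Pr_{f\in\neighb(e)}[e\notin Z_{\alpha|_f}]\le2^{-k/100}$ for all $e\in\cL$ and $\alpha\in H\cap\Lab(e)$.
\end{enumerate}
\end{description}
\end{lemma}

\begin{proof}
Take a prime $p\in[n^{2/k},4n^{2/k}]$. Let $\Enc:[n]\to\F_p^k$ be an injection into the Reed--Solomon code of dimension $k/2$, so that its distance exceeds $k/2$. A \emph{position} is a pair $(\ell,y)\in[k]\times\{0,1\}^k$, and there are $k'=k2^k$ positions. The intended value at $(\ell,y)$ for an assignment $x$ is
\begin{equation}\label{eq:had}
\textstyle\sum_{i\in[k]}y_i\cdot\Enc(x_i)_\ell .
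\end{equation}
An \emph{$i$-edge} is a pair $(y^0,y^1)$ of points of $\{0,1\}^k$ that differ only in coordinate $i$, with $y^0_i=0$. The \emph{difference} of a table of values along this edge in column $\ell$ is the value at $(\ell,y^1)$ minus the value at $(\ell,y^0)$. For the intended table it equals $\Enc(x_i)_\ell$.

Let $V$ consist of all pairs of a position and a value in $\F_p$, with one part for each position. Apply Lemma~\ref{lem:threshold} to $V$, with $k'$ parts and $r=\lfloor k'/200\rfloor$. A bundle assigns a value to each position that its base meets. Call the elements of $[2w]\times[k]$ \emph{cells}. The instance is defined as follows.
\begin{itemize}
\item A left vertex $e$ specifies a sequence of $w$ constraints of $\Pi$, whose variables we list in order as $i_1,\dots,i_{2w}$, and for each cell $(j,\ell)$ an ordered triple of $i_j$-edges. The positions of this cell are the pairs $(\ell,y)$ with $y$ an endpoint of one of the three edges. The positions of $e$ are those of its cells.
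\item A label of $e$ is a bundle on exactly the positions of $e$ for which there are $b_1,\dots,b_{2w}\in[n]$ with two properties. Each pair $(b_{2j-1},b_{2j})$ satisfies the $j$th constraint. In each cell $(j,\ell)$, the difference in column $\ell$ along all three edges is $\Enc(b_j)_\ell$.
\item A right vertex $f$ specifies for each cell $(j,\ell)$ an index in $[3]$ and a point $y\in\{0,1\}^k$. Its positions are the resulting pairs $(\ell,y)$, and its labels are all bundles on exactly these positions.
\item The vertices $e$ and $f$ are adjacent if, in every cell, the point of $f$ is an endpoint of the edge of $e$ that has the index specified by $f$. Projection is restriction of bundles.
\end{itemize}
Labels of different vertices are regarded as distinct.

\paragraph{Runtime and Size.} A uniform neighbor of $e$ picks, independently in each cell, one of the six pairs of an edge index and an endpoint. A uniform neighbor of $f$ picks $w$ independent uniform constraints. This determines the indexed edge of each cell, since exactly one $i_j$-edge passes through a given point. The other two edges of each cell, which we call \emph{free}, are then uniform and independent. Hence the graph is biregular, with $D\le k^w2^{4wk(k-1)}\le e^{k^3}$.

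Since $k'/r\le400$, we have $|A|\le4^{k'}(k'p)^{401}\le n^{803/k}$. A label has at most $12wk$ members, so all labels can be listed in time $n^{O(w)}$.

\paragraph{Completeness.} For a satisfying assignment, the values \eqref{eq:had} form a transversal of $V$. Take a bundle with this base, and restrict it to the positions of each vertex.

\paragraph{Soundness.} Let $X$ be the union of the bases of the labels in $H$. Then $|X|\le12wk(\log n)^{3/2}\le\log^2|V|$, because $\log|V|\ge(2/k)\log n$ and $n$ is large. For a left label $\alpha$ and a set $Y\subseteq V$, call a cell \emph{stray} if the vertex of $\bar\alpha$ at one of its positions lies outside $Y$. Say that $\alpha$ \emph{fits} $Y$ if at most $k/20$ cells are stray.

Let $\beta\in\Lab(f)$. If $\bar\beta\not\subseteq X$, put $Z_\beta=\emptyset$. Otherwise put $X_\beta=X[\tr_X(\beta)]$, which is $r$-thin, and
\[Z_\beta=\{e\in\neighb(f):\text{some label of $e$ fits }X_\beta\}.\]

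\smallskip\noindent\emph{Proof of (ii).} Fix $\alpha\in H\cap\Lab(e)$, choose $f\in\neighb(e)$ uniformly, and let $\beta=\alpha|_f$. If $e\notin Z_\beta$, then $\sigma=\tr_X(\beta)$ is a sequence in $\alpha^t$ such that $\alpha$ does not fit $X[\sigma]$ and yet $\bar\beta\subseteq X[\sigma]$. Now fix any $\sigma\in\alpha^t$ such that $\alpha$ does not fit $X[\sigma]$. In each stray cell, $f$ picks a vertex outside $X[\sigma]$ with probability at least $1/6$. So $\bar\beta\subseteq X[\sigma]$ has probability at most $(5/6)^{k/20}$. A union bound over $\sigma$ gives
\[\Pr[e\notin Z_\beta]\le(12wk)^t(5/6)^{k/20}\le2^{-k/100},\]
since $k$ is large and $\log(6/5)>1/4$.

\smallskip\noindent\emph{Proof of (i).} Fix $\beta\in\Lab(f)$ with $\bar\beta\subseteq X$. Define a table $T$ by taking at each position the value of some vertex of $X_\beta$ there, or $0$ if there is none. Call a position \emph{ambiguous} if $X_\beta$ has two or more vertices there. At most $r$ positions are ambiguous. Let $d^*_i(\ell)$ be a most frequent difference of $T$ along $i$-edges in column $\ell$, and let $\hat x_i\in[n]$ minimize $\dist(\Enc(\hat x_i),d^*_i)$. We can compute the assignment $\hat x$ for all $\beta$ in time $n^{O(w)}$. If one of these has value more than $1-\gamma$, we output it. So assume that $\hat x$ has value at most $1-\gamma$.

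Choose $e\in\neighb(f)$ uniformly. Condition on its constraints, and fix $j\in[2w]$. Let $d(\ell)$ and $d'(\ell)$ be the differences of $T$ in column $\ell$ along the two free edges of cell $(j,\ell)$, and write $d^*=d^*_{i_j}$. As $d(\ell)$ and $d'(\ell)$ are independent and identically distributed, $\Pr[d(\ell)=d'(\ell)]\le\Pr[d(\ell)=d^*(\ell)]$. So the variables
\[\mathbf 1[d(\ell)\neq d^*(\ell)]-\mathbf 1[d(\ell)\neq d'(\ell)],\qquad\ell\in[k],\]
are independent, lie in $[-1,1]$, and have nonpositive means. By Hoeffding's inequality, except with probability $e^{-k/800}$,
\begin{equation}\label{eq:plural}
\dist(d,d^*)\le\dist(d,d')+k/20.
\end{equation}
Next, count the columns $\ell$ in which a free edge of cell $(j,\ell)$ has an ambiguous endpoint. The expected count is at most $4r/2^k\le k/50$, and the columns are independent. By Hoeffding's inequality again, the count is at most $k/20$ except with probability $e^{-k/800}$.

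Suppose that both bounds hold for every $j$, and that some label $\alpha$ of $e$, with values $b_1,\dots,b_{2w}$, fits $X_\beta$. If cell $(j,\ell)$ is not stray and its free edges have no ambiguous endpoint, then $\alpha$ agrees with $T$ on these endpoints. Thus $d(\ell)=d'(\ell)=\Enc(b_j)_\ell$ for all but $k/10$ columns $\ell$. By \eqref{eq:plural},
\[\dist(\Enc(b_j),d^*)\le k/10+k/10+k/20=k/4.\]
The code has distance more than $k/2$, so $b_j=\hat x_{i_j}$. This holds for every $j$, and therefore $\hat x$ satisfies all $w$ constraints of $e$. We conclude that
\[\Pr[e\in Z_\beta]\le(1-\gamma)^w+4we^{-k/800}\le\epsilon/2.\qedhere\]
\end{proof}

\section{Optimal Inapproximability of Parameterized Set Cover}\label{sec:setcover}

We now combine Lemmas~\ref{lem:test} and~\ref{lem:label}.

\begin{theorem}\label{thm:pih}
For all $\gamma,\epsilon\in(0,1)$ there are a constant $c$ and an algorithm with the following behavior. It receives a \csp instance $\Pi$ with $k$ variables over $[n]$, and an integer $\rho$ that is large in terms of $k$ and satisfies $\log\rho\le(\log n)^{4/3}$. In time $n^c\rho^{O(1)}$ it outputs a set system $(\cU,\cS)$ and an integer $K$, bounded by a computable function of $k$, such that:
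\begin{description}
\item[Size:] $n\le|\cS|\le n^c$ and $|\cU|\le\rho\log n$.
\item[Completeness:] If $\val(\Pi)=1$, there is a cover of size $K$.
\item[Soundness:] From any cover of size $(1-\epsilon)K\ln\rho$ one can compute, in time $n^c$, an assignment of value more than $1-\gamma$. In particular, there is no such cover if $\val(\Pi)\le1-\gamma$.
\end{description}
\end{theorem}

\begin{proof}
It suffices to take $\epsilon\le1/10$ and to prove soundness with $1-5\epsilon$ in place of $1-\epsilon$. Add unconstrained variables so that $k$ is even and large in terms of $\gamma$ and $\epsilon$. Since $\rho$ is large in terms of $k$, so is $n$.

Take the label cover instance of Lemma~\ref{lem:label}. Let $\Gamma$ be the $k$-partite graph on $[k]\times[n]$ in which $(i,b)$ and $(i',b')$, for $i\neq i'$, are adjacent if $b,b'$ satisfy all constraints between variables $i$ and $i'$. Its $k$-cliques are the satisfying assignments of $\Pi$. Let $I$, $\Omega$ and $\cT$ be given by Lemma~\ref{lem:test} for $\Gamma$. Put
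\[W=\lceil K_0/\epsilon\rceil,\qquad K=|\cL|(W+K_0)\le(1+\epsilon)W|\cL|.\]

For $f\in\cR$, a \emph{pointer} is a pair $(e,j)\in\neighb(f)\times\{0,\dots,W\}$. Elements of the universe are triples $(f,\theta,z)$, where $\theta$ gives a pointer $\theta_\beta$ to each $\beta\in\Lab(f)$ and $z\in\Omega^I$. We regard $(\theta,z)$ as a string indexed by $\Lab(f)\,\dot\cup\, I$, over the product of the pointer alphabet and $\Omega$, with only the relevant component read at each coordinate. For each $f$, we put into $\cU$ the strings given by Lemma~\ref{lem:box} with
\[h=\lfloor(\log\rho)^{5/4}\rfloor,\qquad\Lambda=\lceil\rho^{1-\epsilon}\rceil.\]
For each $e\in\cL$ and $\alpha\in\Lab(e)$, the family $\cS$ contains the sets
\begin{align*}
S_{\alpha,j}&=\{(f,\theta,z)\in\cU: f\in\neighb(e),\ \theta_{\alpha|_f}=(e,j)\}&&\text{for }j\in[W],\\
S_{\alpha,\tau}&=\{(f,\theta,z)\in\cU: f\in\neighb(e),\ \theta_{\alpha|_f}=(e,0),\ \tau\text{ rejects }z\}&&\text{for }\tau\in\cT.
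\end{align*}
We add empty sets if needed so that $|\cS|\ge n$, and ignore them below.

\paragraph{Runtime and Size.} There are $n^{O(w)}$ sets. Since $\rho$ is large in terms of $k$,
\[|\cU|\le|\cR|\cdot\Lambda\cdot2^{(\log\rho)^{5/6}}\cdot O(w\log n)\le\rho\log n.\]
The time bound follows from Lemmas~\ref{lem:box}, \ref{lem:test} and~\ref{lem:label}.

\paragraph{Completeness.} Take a satisfying labeling $(\alpha_e),(\beta_f)$, and the $K_0$ tests from Lemma~\ref{lem:test}. For each $e$, choose $S_{\alpha_e,j}$ for all $j\in[W]$ and $S_{\alpha_e,\tau}$ for these $K_0$ tests. This makes $K$ sets. Given $(f,\theta,z)$, write $\theta_{\beta_f}=(e,j)$. If $j\ge1$, the element lies in $S_{\alpha_e,j}$. If $j=0$, it lies in $S_{\alpha_e,\tau}$ for a chosen test $\tau$ that rejects $z$.

\paragraph{Soundness.} Let $\cC$ be a family of at most $(1-5\epsilon)K\ln\rho$ sets, so that $|\cC|\le(\log n)^{3/2}$. Let $H$ and $\cT'$ be the left labels and the tests that occur in $\cC$. Run the algorithm of Lemma~\ref{lem:label} on $H$. Also search the vertices named by $\cT'$ for a $k$-clique, which takes time polynomial in $n$ because $n$ is large. If either step succeeds, we have the required assignment. Otherwise we have the sets $Z_\beta$, the string $z^*$ and the sets $I_\tau$, and we show that $\cC$ is not a cover.

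For $\beta\in\Lab(f)$ and $e\in\neighb(f)$, let $\nu(\beta,e)$ be the number of sets in $\cC$ whose label $\alpha$ lies in $\Lab(e)$ and satisfies $\alpha|_f=\beta$. Put
\[\mu_\beta=\frac1D\sum_{e\in\neighb(f)}\nu(\beta,e),\qquad\mu'_\beta=\frac1D\sum_{e\in\neighb(f)\setminus Z_\beta}\nu(\beta,e).\]
For uniform $f\in\cR$, biregularity and property (ii) give
\[\Exp_f\sum_{\beta\in\Lab(f)}\mu_\beta=\frac{|\cC|}{|\cL|},\qquad\Exp_f\sum_{\beta\in\Lab(f)}\mu'_\beta\le2^{-k/100}\frac{|\cC|}{|\cL|}.\]
As $W$ is polynomial in $k$ and $k$ is large, $k^42^{-k/100}W\le\epsilon$. So we can fix $f$ with
\begin{equation}\label{eq:cost}
\sum_{\beta\in\Lab(f)}\Big(\frac{\mu_\beta}{(1-\epsilon)W}+k^4\mu'_\beta\Big)
\le\Big(\frac1{1-\epsilon}+\epsilon\Big)\frac{|\cC|}{W|\cL|}
\le(1+4\epsilon)\frac{|\cC|}K\le(1-\epsilon)\ln\rho.
\end{equation}

We describe a box of strings $(\theta,z)$ for which $(f,\theta,z)$ lies in no set of $\cC$. The \emph{cost} of a restriction is the natural logarithm of the factor by which it reduces the volume. Call $\beta\in\Lab(f)$ \emph{light} if $\nu(\beta,e)>0$ for at most $\epsilon D$ neighbors $e$, and \emph{heavy} otherwise.

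\smallskip\noindent\emph{Light labels.} Each set counted by some $\nu(\beta,e)$ can contain $(f,\theta,z)$ for only one value of $\theta_\beta$. We forbid all these values. They form a fraction $\lambda\le\min(\epsilon,\mu_\beta/W)$ of the pointers. So the cost is $-\ln(1-\lambda)\le\mu_\beta/((1-\epsilon)W)$.

\smallskip\noindent\emph{Heavy labels.} Property (i) gives $\mu'_\beta\ge\epsilon/2$. It also shows that at least $D/2$ neighbors lie outside $Z_\beta$, so one of them, say $e_\beta$, has $\nu(\beta,e_\beta)\le2\mu'_\beta$. We require $\theta_\beta=(e_\beta,0)$. Among the sets whose label projects to $\beta$, this avoids all except those of the form $S_{\alpha,\tau}$ counted by $\nu(\beta,e_\beta)$. For each of those we require $z$ to agree with $z^*$ on $I_\tau$, so that $\tau$ accepts $z$. Since $k$ is large, the cost is at most
\[\ln(D(W+1))+2\mu'_\beta Q\ln|\Omega|\le\Big(\frac2\epsilon\big(k^3+\ln(W+1)\big)+4Qk^2\Big)\mu'_\beta\le k^4\mu'_\beta.\]

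\smallskip
These restrictions are compatible. Different labels $\beta$ restrict different pointers, and all restrictions on $z$ refer to the same string $z^*$. By \eqref{eq:cost}, they define a box of volume at least $\rho^{-(1-\epsilon)}\ge1/\Lambda$. It restricts at most $(Q+1)|\cC|\le h$ coordinates. So $\cU$ contains an element $(f,\theta,z)$ with $(\theta,z)$ in this box, and $\cC$ does not cover it.
\end{proof}

\begin{cor}\label{cor:pih}
For all $\gamma,\epsilon\in(0,1)$, there is an \FPT reduction that maps satisfiable \csp instances to set systems with a cover of size $K$, and instances of value at most $1-\gamma$ to set systems with no cover of size $(1-\epsilon)K\ln N$. From a cover of the latter size one can compute an assignment of value more than $1-\gamma$ in \FPT time.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:pih} with $\epsilon/2$ and $\rho=n^{\lceil c\rceil}$, after making $n$ large in terms of $k$. Then $n\le N\le\rho\log n+n^c\le\rho^{1+\epsilon/2}$, and so $(1-\epsilon)\ln N\le(1-\epsilon/2)\ln\rho$.
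\end{proof}

This proves Theorem~\ref{thm:pihintro}.

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
The implication (b)$\Rightarrow$(c) is immediate, and (a)$\Rightarrow$(b) is proved in Appendix~\ref{app:converse}. Assume (c) for some $\epsilon\in(0,1)$. Given $\gamma$ and a satisfiable instance, apply Corollary~\ref{cor:pih} with $\gamma$ and $\epsilon/2$. As $N\ge n$ is large, the algorithm from (c) returns a cover of size $(1-\epsilon/2)K\ln N$. From this cover we compute an assignment of value more than $1-\gamma$.
\end{proof}

\section{Open Problems}\label{sec:open}

The main remaining question is the following.

\begin{center}
\textit{Is it \Wone-hard to approximate $k$-\setcover within $(1-\epsilon)\ln N$?}
\end{center}

By Corollary~\ref{cor:pih}, the answer is yes if \csp with some constant gap is \Wone-hard. Conversely, by Theorem~\ref{thm:equiv}, a positive answer would rule out the algorithms in item (a) of that theorem unless \Wone has randomized \FPT algorithms. The same is true with any positive constant in place of $1-\epsilon$.

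A second question concerns the running time. Theorem~\ref{thm:wone} raises the parameter from $k$ to $\binom k{103}$. Can the gap $\Omega_k(\log N)$ be obtained with a linear increase?

\appendix

\section{Hitting Sets for Boxes}\label{app:box}

\begin{proof}[Proof of Lemma~\ref{lem:box}]
Suppose that $\phi:I\to[h^2]$ is injective on the coordinates restricted by a box. Then $\phi$ carries the box to a box in $\Omega^{[h^2]}$ of the same volume. If $z$ lies in the new box, $z\circ\phi$ lies in the original one. By Theorem~\ref{thm:hash}, it therefore suffices to treat $I=[h^2]$ with $\Lambda\cdot2^{O(\sqrt h\log h)}$ strings.

Let $s=\lceil\sqrt h\,\rceil$, and call a box \emph{small} if it restricts at most $s$ coordinates. As $h$ is large, there are at most $(h^22^{|\Omega|})^s\le h^{3s}<e^h$ small boxes. For each integer $j$ with $0\le j\le\lceil s\log|\Omega|\rceil$, we build a set $H_j$ of at most $2^jh$ strings that meets all small boxes of volume at least $2^{-j}$. A random string lies, in expectation, in at least a $2^{-j}$ fraction of the boxes not yet met. The method of conditional expectations finds a string that does as well. After $2^jh$ such steps fewer than $e^h\cdot e^{-h}=1$ boxes remain. This takes time $2^{O(s\log h)}$.

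Now consider every division of $[h^2]$ into $s$ possibly empty intervals, every sequence $j_1,\dots,j_s$ in the above range with $\sum_ij_i\le\log\Lambda+s$, and every choice of strings $z_i\in H_{j_i}$. Output the string that copies $z_i$ on the $i$th interval. For a fixed division and sequence there are at most $(2h)^s\Lambda$ choices, so the total is $\Lambda\cdot2^{O(s\log h)}$.

Take a box of volume at least $1/\Lambda$ that restricts at most $h\le s^2$ coordinates. Divide $[h^2]$ so that each interval has at most $s$ of these coordinates. The restrictions in the $i$th interval define a small box of some volume $v_i\ge|\Omega|^{-s}$, and $\prod_iv_i\ge1/\Lambda$. With $j_i=\lceil\log(1/v_i)\rceil$, some $z_i\in H_{j_i}$ lies in that small box. The corresponding output lies in the given box.
\end{proof}

\section{From Algorithms for \csp to Algorithms for $k$-\setcover}\label{app:converse}

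We prove (a)$\Rightarrow$(b) in Theorem~\ref{thm:equiv}, following \cite{KLM24,DIMV14}. Fix a rational $\delta\in(0,e^{-1/\epsilon}]$. We may assume that $N$ is large. It suffices to give a procedure which, for any nonempty $\cU'\subseteq\cU$, finds with probability $1-2/N^2$ a $k$-tuple of sets that leaves at most a $\delta$ fraction of $\cU'$ uncovered. Applying it repeatedly to the uncovered elements covers $\cU$ within $1+\epsilon\ln|\cU|$ rounds.

\paragraph{Sampling.} Let $b=\lceil\log N/\log(2k)\rceil$ and $M=\lceil8(k+2)\log(2k)/\delta\rceil$. Sample $M$ blocks, each of $b$ independent uniform elements of $\cU'$, and count sampled elements with multiplicity. Consider a $k$-tuple that leaves more than a $\delta$ fraction of $\cU'$ uncovered. By the Chernoff bound, it leaves at most $\delta Mb/2$ sampled elements uncovered with probability at most $e^{-\delta Mb/8}\le N^{-k-2}$. By a union bound, it now suffices to find a $k$-tuple that leaves at most $\delta Mb/2$ sampled elements uncovered.

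\paragraph{The instances.} Enumerate all integers $m_{j,i}\in\{0,\dots,k\}$, for $j\in[M]$ and $i\in[k]$, such that $\sum_im_{j,i}\le2k$ for each $j$. The number of choices depends only on $k$ and $\delta$. For each choice, form a \csp instance with variables $S_1,\dots,S_k\in\cS$ and $\phi_1,\dots,\phi_M$. Here $\phi_j$ ranges over the maps from block $j$ to $[k]$ with $|\phi_j^{-1}(i)|\le m_{j,i}b/k$ for all $i$. There are at most $k^b\le2kN$ such maps, and we discard the choice if there are none. Include $m_{j,i}$ copies of the constraint that $S_i$ contains all elements of $\phi_j^{-1}(i)$. Duplicating symbols and adding variables brings the instance into the form of Section~\ref{sec:prelim}.

\paragraph{Correctness.} Take a cover $S_1,\dots,S_k$, and let $\phi_j$ send each sampled element to the index of a set that contains it. The choice $m_{j,i}=\lceil k|\phi_j^{-1}(i)|/b\rceil$ then gives a satisfiable instance. In any of the instances, an assignment of value at least $1-\delta/4$ violates at most $\delta kM/2$ constraints. Each violated constraint accounts for at most $b/k$ uncovered sampled elements, so the sets of this assignment leave at most $\delta Mb/2$ of them uncovered. We run the algorithm from (a), with $\gamma=\delta/4$, on every instance $O(\log N)$ times, stopping each run at its time bound. We return the $k$-tuple that covers the most sampled elements. \qed

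\end{document}
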